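# Haupt's theorem for pairs and triples of abelian differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haupt, and later Kapovich, determined which cohomology classes of a closed surface are represented by a holomorphic 1-form for some complex structure. Bogomolov asked the same question for several classes at once. We solve this problem completely for two classes, in every genus. For three classes we solve it in genus at least 7 whenever the periods are not discrete. For four or more classes, the realizable ones are known to have measure zero. The main tool is an all-or-nothing theorem for arbitrary families of abelian varieties, which combines Ratner's theorem with the Ax–Lindemann theorem.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge2$, let $H=H^1(S,\mathbb Q)$, and let $\omega$ be the intersection form. A complex subspace $V\subset H_{\mathbb C}$ is *admissible* if it satisfies Riemann's bilinear relations:
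$$\omega|_V=0,\qquad i\,\omega(v,\bar v)>0\quad(0\ne v\in V).$$
It is *realizable* if $V\subset H^{1,0}$ for some complex structure on $S$ compatible with the orientation. Realizability is invariant under $\mathrm{Sp}(2g,\mathbb Z)$. Admissible subspaces of dimension $k=1,2,3$ will be called *lines*, *pairs* and *triples*.

**Problem** (Bogomolov; see [De]). Determine the realizable subspaces of dimension $k$.

For $k=g$ this is the Schottky problem.

Put $W=W(V)=(V\oplus\bar V)\cap H_{\mathbb R}$. Call $V$ *rational* if $W$ is defined over $\mathbb Q$. Equivalently, the period group $\Lambda=\operatorname{im}(H_1(S,\mathbb Z)\to V^*)$ is discrete. In that case $A=V^*/\Lambda$ is an abelian variety, and the periods define a homotopy class of maps $S\to A$. Let $\beta\in H_2(A,\mathbb Z)$ be the image of $[S]$.

The *type* of $V$ is the type $(d_1,\dots,d_k)$ of $\beta$, regarded as an alternating form on $H^1(A,\mathbb Z)$. For a line, the type is a single integer, the *degree*. For a pair, $\beta$ is an ample class on the surface $A$, with $\beta^2=2d_1d_2$.

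A sum of rational subspaces of $V$ is rational. So every admissible $V$ has a largest rational subspace $V_{\rm rat}$.

### Previous results

Haupt [Ha] proved that a line is realizable unless it is rational of degree one. Kapovich [Ka] reproved this for $g\ge3$ using Ratner's theorem. The refinements in [CDF], [BJJP] and [LF] also concern a single form.

Pairs and triples were studied by Bogomolov–Soloviev–Yotov [BSY] and Déev [De]. Déev showed that the relevant period map is generically submersive for $k=2,3$ and nowhere submersive for $k\ge4$. By Moore's ergodicity theorem, *almost every* pair or triple is therefore realizable, while for $k\ge4$ almost no subspace is. He also related rational pairs to nodal curves on abelian surfaces and formulated a Haupt-type condition for them. Curves of given genus in the primitive class of a *general* polarized abelian surface are described in [KLM] and [Za].

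### New results

**Theorem A.** *Let $g\ge2$. A pair $V$ is realizable if and only if neither of the following holds.*

* **(H1)** *$V$ contains a rational line of degree one.*
* **(H2)** *$V$ is rational, $\beta^2<2g-2$, and either $\beta$ is primitive, or $\beta=p\beta_0$ with $p$ prime and $\beta_0\cdot E=1$ for some elliptic curve $E\subset A$.*

For $k<g$, call $V$ *exceptional* if $W^\perp_{\mathbb C}$ lies in a subspace of $H_{\mathbb C}$ that is not defined over $\mathbb Q$ and whose distinct $\operatorname{Aut}(\mathbb C)$-conjugates are pairwise orthogonal. Some conjugate of $W^\perp_{\mathbb C}$ then lies in $W_{\mathbb C}$. Hence **there are no exceptional subspaces if $g>2k$**. For $k=1$ and $g=2$, they are spanned by the eigenforms for real multiplication by quadratic fields.

**Theorem B.** *Let $g\ge4$.*

1. *Let $V$ be a triple with non-discrete period group. If $g\le6$, assume that $V$ is not exceptional. Then $V$ is realizable if and only if it contains no rational line of degree one and no pair satisfying* (H2).
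2. *For all but finitely many of the types occurring in genus $g$, the rational triples of that type are realizable for all $(A,\beta)$ in a nonempty Zariski-open subset of their moduli space.*

The method is not specific to Jacobians. Say that a principally polarized abelian variety $X$ *realizes* $V$ if $V\subset H^{1,0}(X)$ under some symplectic isomorphism $H^1(X,\mathbb Z)\cong H_{\mathbb Z}$.

**Theorem C.** *Let $1\le k<g$. Let $Y\subset\mathcal A_g$ be an irreducible locally closed subvariety, contained in no proper special subvariety, with $\dim Y\ge kg-\binom k2$. Then every non-exceptional admissible $k$-plane with $V_{\rm rat}=0$ is realized by a Zariski-dense set of points of $Y$.*

The dimension bound is sharp: below it, the realized planes have measure zero.

For example, for $g\ge7$, *every* homomorphism $H_1(S,\mathbb Z)\to\mathbb C^3$ that has dense image and satisfies Riemann's relations is realized on a Zariski-dense set of curves in $\mathcal M_g$. For $g\ge5$, every pair with $V_{\rm rat}=0$ is realized on a hyperelliptic curve.

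Two cases are not settled here: exceptional triples in genus 4, 5 and 6, and the rational triples not covered by Theorem B(2). The latter is an algebraic question about genera of curves on abelian threefolds, and it does involve further obstructions. For instance, type $(1,1,1)$ is never realizable for $g\ge4$, since Jacobians are indecomposable.

The combination of an openness theorem with Ratner's theorem is Kapovich's idea. For $k>1$, however, the orbit closures have continuous moduli, and there is no $\mathrm{SL}_2(\mathbb R)$-action to normalize them. We show instead that the bad set is algebraic along each rational Siegel subspace, and use Ax–Lindemann to enlarge it. The use of Ax–Schanuel in Theorem C follows the literature on likely intersections, such as [ES]. Existence theorems for products of modular curves, also based on Ratner's theorem, are proved in [As].

## 2. Preliminaries

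### 2.1. Notation

Here and in §3, $H$ may be any rational symplectic space, of dimension $2n$. The notions of admissible, rational and exceptional subspace carry over. The admissible $k$-planes form a complex manifold $X_k$ of dimension $k(2n-k)-\binom k2$, on which $G=\mathrm{Sp}(H_{\mathbb R})$ acts transitively.

For a symplectic subspace $W\subset H_{\mathbb R}$, let $\mathfrak H(W)=\{V:W(V)=W\}$ be its Siegel space. Put $\mathfrak H=\mathfrak H(H_{\mathbb R})$. For $V\in X_k$, the submanifold
$$\mathfrak H_V=\{F\in\mathfrak H:F\supset V\}=\{V\oplus V^\flat:V^\flat\in\mathfrak H(W^\perp)\}$$
has codimension $kn-\binom k2$.

Let $J_V$ be the complex structure on $W$ that acts by $i$ on $V$. Rational subspaces of $V$ correspond to $J_V$-stable subspaces of $W$ defined over $\mathbb Q$.

Arithmetic quotients of Siegel spaces are quasi-projective, and the natural maps between them are algebraic (Baily–Borel, Borel).

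### 2.2. Quoted theorems

Let $\Gamma\subset\mathrm{Sp}(H)$ be an arithmetic group, and let $\pi:\mathfrak H\to\Gamma\backslash\mathfrak H$ be the projection. An *irreducible algebraic subset* of $\mathfrak H$ is an irreducible analytic component of the intersection of $\mathfrak H$ with a subvariety of the Lagrangian Grassmannian.

**(R)** [Ra], [Sh, Prop. 3.2]. Let $U\subset G$ be generated by unipotent one-parameter subgroups, and let $\mathbf L$ be the smallest $\mathbb Q$-subgroup containing $U$. Then $\overline{\Gamma U}=\Gamma\,\mathbf L(\mathbb R)^\circ$.

**(AL)** [PT]. Let $Y\subset\Gamma\backslash\mathfrak H$ be Zariski closed. Every irreducible algebraic subset of $\pi^{-1}Y$ lies in a weakly special subset $\mathcal D\subset\pi^{-1}Y$.

We use the following standard property. If $F\in\mathcal D$, then $\mathcal D=\mathbf M(\mathbb R)^\circ F$ for a semisimple $\mathbb Q$-subgroup $\mathbf M$ normalized by the circle $\exp(\theta J_F)$.

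**(AS)** [MPT]. Let $Y\subset\Gamma\backslash\mathfrak H$ and $Z\subset\mathfrak H$ be irreducible and algebraic. A component of $Z\cap\pi^{-1}Y$ of dimension greater than $\dim Z+\dim Y-\dim\mathfrak H$ lies in a proper weakly special subset.

### 2.3. Rational subspaces of $H^1(S,\mathbb C)$

**Lemma 2.1.**

1. *Rational $k$-planes with isomorphic invariants $(A,\beta)$ are equivalent under $\mathrm{Sp}(2g,\mathbb Z)$.*
2. *Invariants $(A,\beta)$ of type $(d_1,\dots,d_k)$ occur in genus $g$ if and only if at most $g-k$ of the $d_i$ exceed 1.*

*Proof.* The primitive lattice $N=W\cap H_{\mathbb Z}$ is $H^1(A,\mathbb Z)$ with the form $\beta$. Put $N'=W^\perp\cap H_{\mathbb Z}$. As $H_{\mathbb Z}$ is unimodular, $H_{\mathbb Z}/(N\oplus N')$ is the graph of an anti-isometry $N^*/N\to N'^*/N'$. So $N$ and $N'$ have the same elementary divisors greater than 1. This determines $N'$ up to isometry and proves necessity in (2).

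Two such anti-isometries differ by an isometry of $N'^*/N'$, and every such isometry lifts to $N'$ [Br]. Hence any isometry between two such lattices $N$ extends to $H_{\mathbb Z}$. This proves (1).

For sufficiency in (2), let $x_1,y_1,x_2,y_2$ be a symplectic basis. Then $x_1$ and $dy_1+x_2$ span a primitive plane of type $(d)$. Take orthogonal sums of these and of unimodular planes. ∎

Thus a rational $V$ is realizable if and only if there are a smooth curve $C$ of genus $g$ and a morphism $f:C\to A$ that is surjective on $H_1(\cdot,\mathbb Z)$ and has $f_*[C]=\beta$.

The rational lines in a rational pair correspond to the elliptic curves $E\subset A$. The line pulled back from $A/E$ has degree $\beta\cdot E$.

## 3. The all-or-nothing theorem

Let $\Gamma\subset\mathrm{Sp}(H)$ be a torsion-free arithmetic group, and let $1\le k<n$. Let $\phi:Y\to\Gamma\backslash\mathfrak H$ be a morphism from a quasi-projective variety, possibly reducible. Define
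$$\Sigma_k(Y)=\{V\in X_k: V\subset F\text{ for some }F\text{ with }\pi(F)\in\phi(Y)\}.$$

**Theorem 3.1.** *If $\Sigma_k(Y)$ has positive measure, then it contains every non-exceptional $V\in X_k$ with $V_{\rm rat}=0$.*

Stratifying $Y$, we may assume that it is smooth and irreducible. Consider the complex manifold
$$\mathcal G=\{(y,F,V):\phi(y)=\pi(F),\ V\subset F,\ \dim V=k\}$$
and its projection $p:\mathcal G\to X_k$. Put
$$e=\dim\mathcal G-\dim X_k=\dim Y-kn+\tbinom k2 .$$
Call a point of $\mathcal G$ *regular* if the fibre of $p$ has local dimension $e$ there. By semicontinuity of fibre dimension and Remmert's open mapping theorem, the regular points form an open set on which $p$ is open.

Let $\mathcal O\subset\Sigma_k(Y)$ be the image of the regular points. It is open and $\Gamma$-invariant. By Sard's theorem, it is nonempty if $\Sigma_k(Y)$ has positive measure.

**Lemma 3.2.** *Let $W'\subset H_{\mathbb R}$ be a rational symplectic subspace of dimension $2k$. Then $\mathcal O\cap\mathfrak H(W')$ is the preimage of a Zariski-open subset of an arithmetic quotient of $\mathfrak H(W')$.*

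*Proof.* Choose arithmetic groups $\Gamma_1\subset\mathrm{Sp}(W')$ and $\Gamma_2\subset\mathrm{Sp}(W'^\perp)$ with $\Gamma_1\times\Gamma_2\subset\Gamma$. Let $S_1,S_2$ be the corresponding quotients of Siegel spaces, and form the algebraic variety
$$T=Y\times_{\Gamma\backslash\mathfrak H}(S_1\times S_2).$$
The fibre of $T\to S_1$ over $[V]$ is $\Gamma_2\backslash p^{-1}(V)$. The locus in $T$ where the local fibre dimension equals $e$ is constructible. By Chevalley's theorem, so is its image $\Gamma_1\backslash(\mathcal O\cap\mathfrak H(W'))$. A constructible set that is open in the classical topology is Zariski open. ∎

Identify $\mathfrak{sp}(H)$ with $\operatorname{Sym}^2H$, letting $uv$ act by $x\mapsto\omega(u,x)v+\omega(v,x)u$. Given a Lie subalgebra $\mathfrak l\subset\operatorname{Sym}^2H_{\mathbb C}$, call a subspace $\mathcal E\subset H_{\mathbb C}$ *$\mathfrak l$-full* if $\operatorname{Sym}^2\mathcal E\subset\mathfrak l$.

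**Lemma 3.3.** *If $\mathcal E$ and $\mathcal E'$ are $\mathfrak l$-full and not orthogonal, then $\mathcal E+\mathcal E'$ is $\mathfrak l$-full.*

*Proof.* We have $[u^2,v^2]=4\omega(u,v)\,uv$. So $uv\in\mathfrak l$ for a dense set of $(u,v)\in\mathcal E\times\mathcal E'$, and hence for all. ∎

*Proof of Theorem 3.1.* The set $\mathcal B=X_k\setminus\mathcal O$ is closed, $\Gamma$-invariant and proper. Suppose that it contains a non-exceptional $V$ with $V_{\rm rat}=0$. We show that $\mathcal B=X_k$, a contradiction.

Let $W=W(V)$, and let $R\subsetneq W$ be the real span of the rational vectors in $W$. Let $G_R\subset G$ be the pointwise stabilizer of $R$. It is an extension of a symplectic group by a unipotent group, so it is connected. Its Lie algebra is $\operatorname{Sym}^2R^\perp$.

**Step 1: $G_RV\subset\mathcal B$.** The group $U=\mathrm{Sp}(W^\perp)$ fixes $V$. With $\mathbf L$ as in (R), we therefore have $\mathbf L(\mathbb R)^\circ V\subset\mathcal B$.

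Let $\mathfrak l$ be the complex Lie algebra of $\mathbf L$, and let $\mathcal E$ be a maximal $\mathfrak l$-full subspace containing $W^\perp_{\mathbb C}$. Since $\mathfrak l$ is defined over $\mathbb Q$, all conjugates of $\mathcal E$ are maximal $\mathfrak l$-full. By Lemma 3.3, distinct conjugates are orthogonal.

As $V$ is not exceptional, $\mathcal E$ is defined over $\mathbb Q$. Then $\mathcal E^\perp\subset W_{\mathbb C}$ is also defined over $\mathbb Q$, so $\mathcal E^\perp\subset R_{\mathbb C}$. Thus $R^\perp_{\mathbb C}$ is $\mathfrak l$-full, and $G_R\subset\mathbf L(\mathbb R)^\circ$.

**Step 2: $\mathfrak H(W')\subset\mathcal B$ for every rational symplectic $W'\supset R$ of dimension $2k$.** By Witt's theorem there is $h\in G_R$ with $hW=W'$. Put
$$V'=hV,\qquad J=J_{V'},\qquad R'=R^\perp\cap W'\ne0 .$$
Let $\mathbf G'$ be the pointwise stabilizer of $R$ in $\mathrm{Sp}(W')$. Its Lie algebra is $\operatorname{Sym}^2R'$.

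By Step 1 and Lemma 3.2, the set $\mathcal B'=\mathcal B\cap\mathfrak H(W')$ is analytic and contains $\mathbf G'(\mathbb R)V'$. A holomorphic germ at $1\in\mathbf G'(\mathbb C)$ that vanishes on the real points is zero. So $\mathcal B'$ contains a neighbourhood of $V'$ in the algebraic orbit $\mathbf G'(\mathbb C)V'$. It therefore contains the irreducible algebraic subset with this germ.

By Lemma 3.2 and (AL), this germ lies in a weakly special subset
$$\mathcal D=\mathbf M(\mathbb R)^\circ V'\subset\mathcal B'.$$
Let $\mathfrak m$ be the real Lie algebra of $\mathbf M$. It suffices to show that $\mathfrak m=\mathfrak{sp}(W')$.

Let $0\ne a\in R'$ and $b=Ja$. The curve $\exp(ta^2)V'$ lies in $\mathcal D$ for small $t$. So $a^2\in\mathfrak m+\mathfrak k$, where $\mathfrak k$ is the centralizer of $J$. Applying $1-\operatorname{Ad}J$ gives $a^2-b^2\in\mathfrak m$. Conjugating by $\exp(\frac\pi4J)$ gives $ab\in\mathfrak m$.

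Since $\omega(a,b)\ne0$, these two elements generate $\operatorname{Sym}^2\langle a,b\rangle\cong\mathfrak{sl}_2$. Hence $a^2\in\mathfrak m$. This shows that $R'_{\mathbb C}$ is $\mathfrak m_{\mathbb C}$-full.

Let $\mathcal E'\subset W'_{\mathbb C}$ be a maximal $\mathfrak m_{\mathbb C}$-full subspace containing $R'_{\mathbb C}$. Fix a rational vector $0\ne a\in R'$.

* The subspace $J\mathcal E'$ is full, and it is not orthogonal to $\mathcal E'$ because $\omega(a,Ja)\ne0$. So $J\mathcal E'=\mathcal E'$.
* For $\sigma\in\operatorname{Aut}(\mathbb C)$, the subspace $\sigma\mathcal E'$ is full and contains $a$, while $Ja\in\mathcal E'$. So $\sigma\mathcal E'=\mathcal E'$.

The orthogonal complement of $\mathcal E'$ in $W'_{\mathbb C}$ is therefore defined over $\mathbb Q$, stable under $J$, and contained in $R_{\mathbb C}$. Since $h$ fixes $R$ pointwise, this complement is also stable under $J_V$. As $V_{\rm rat}=0$, it vanishes. So $\mathfrak m=\mathfrak{sp}(W')$.

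**Step 3: $\mathcal B=X_k$.** The subspace $W$ is a limit of rational symplectic subspaces containing $R$. Since $\mathcal B$ is closed, Step 2 gives $\mathfrak H(W)\subset\mathcal B$. That is, $U'V\subset\mathcal B$ for $U'=\mathrm{Sp}(W)\times\mathrm{Sp}(W^\perp)$.

Apply (R) to $U'$, and let $\mathfrak l'\supset\mathfrak l$ be the resulting Lie algebra. Both $W_{\mathbb C}$ and $R^\perp_{\mathbb C}$ are $\mathfrak l'$-full. They are not orthogonal, because $W\not\subset R$, and their sum is $H_{\mathbb C}$. By Lemma 3.3, $\mathfrak l'=\mathfrak{sp}(H_{\mathbb C})$. Hence $\Gamma U'V$ is dense, and $\mathcal B=X_k$. ∎

*Proof of Theorem C.* Pass to level 3. It suffices to realize $V$ in an arbitrary smooth nonempty Zariski-open subset of $Y$, which we again call $Y$.

Choose $F$ above a point of $Y$ that lies in no proper special subvariety, and choose any $k$-plane $V'\subset F$. As $\mathrm{Sp}_{2g}$ is almost simple, the only weakly special subsets through $F$ are $\{F\}$ and $\mathfrak H$. Since $e\ge0$, (AS) shows that $\mathfrak H_{V'}\cap\pi^{-1}Y$ has dimension $e$ at $F$. Thus $\mathcal O\ne\emptyset$, and Theorem 3.1 applies. ∎

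From now on $H=H^1(S,\mathbb Q)$.

**Corollary 3.4.** *Let $V$ be a non-rational, non-exceptional admissible $k$-plane. Suppose that the realizable planes have nonempty interior in the manifold of admissible $k$-planes containing $V_{\rm rat}$. Then $V$ is realizable.*

*Proof.* Let $j=\dim V_{\rm rat}$, and let $H'\subset H$ be the orthogonal complement of $W(V_{\rm rat})$. Let $\Gamma$ consist of the elements of the level 3 subgroup of $\mathrm{Sp}(2g,\mathbb Z)$ that fix $W(V_{\rm rat})$ pointwise. The map $F'\mapsto V_{\rm rat}\oplus F'$ induces a morphism $\Gamma\backslash\mathfrak H(H'_{\mathbb R})\to\mathcal A_g[3]$. Let $Y$ be its fibre product with the Torelli map $\mathcal M_g[3]\to\mathcal A_g[3]$.

The admissible $k$-planes containing $V_{\rm rat}$ are the sums $V_{\rm rat}\oplus V_1$ with $V_1\subset H'_{\mathbb C}$ admissible. Such a sum is realizable exactly when $V_1\in\Sigma_{k-j}(Y)$. For the given $V$, the summand $V_1$ is non-exceptional and has no rational part. Apply Theorem 3.1 to $H'$. ∎

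## 4. Pairs in low genus

Fix a symplectic basis $a_i,b_i$ of $H_1(S,\mathbb Z)$. A pair $V$ is the row span of a matrix $(P\ Q)$ of $a$-periods and $b$-periods. Admissibility implies that $P$ has rank 2 and that $QP^t$ is symmetric. In terms of period matrices,
$$\mathfrak H_V=\{\tau:P\tau=Q\}.\tag{1}$$
This is an open subset of an affine space with direction $\operatorname{Sym}^2(\ker P)$.

A *splitting* is an involution $\iota$ acting by $+1$ and $-1$ on the summands of a nontrivial orthogonal decomposition $H_{\mathbb Z}=H_+\oplus H_-$. A point of $\mathfrak H$ is decomposable as a principally polarized abelian variety exactly when some splitting fixes it.

If $\iota V\ne V$, every $\iota$-fixed $F\in\mathfrak H_V$ contains $V+\iota V$, which has dimension at least 3. Hence
$$\iota V\neq V\ \Longrightarrow\ \dim(\mathfrak H_V\cap\operatorname{Fix}\iota)\le\tbinom{g-2}2 .\tag{2}$$

**Proposition 4.1.** *If $g\le3$, a pair satisfying neither* (H1) *nor* (H2) *is realizable.*

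*Proof.* In dimension at most 3, every indecomposable principally polarized abelian variety is a Jacobian [OU]. This settles $g=2$.

Suppose that $g=3$ and $V$ is not realizable. By Baire's theorem, a single splitting $\iota$ fixes the curve $\mathfrak H_V$ pointwise. By (2), $\iota V=V$. On the plane $W^\perp$, the symplectic involution $\iota$ equals $\pm1$. So one of $H_\pm$ spans a $J_V$-stable subspace of $W$. If this summand has rank 2, then (H1) holds. If it has rank 4, then $V$ is rational of type $(1,1)$, and (H2) holds. ∎

In genus 4 we use Schottky's modular form $\Psi$, of weight 8. We need two classical facts.

* The zero set of $\Psi$ is the closure of the Jacobian locus [Ig1]. It contains all decomposable points, and its indecomposable points are Jacobians of smooth curves.
* Expand $\Psi$ in the off-diagonal entries of $\tau$. Its lowest-order term is a nonzero constant times $\prod_i\Delta(\tau_{ii})$ times Poincaré's polynomial
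$$\Pi=r_1^2r_2^2+r_1^2r_3^2+r_2^2r_3^2-2r_1r_2r_3(r_1+r_2+r_3).$$
Here $r_1=\tau_{12}\tau_{34}$, $r_2=\tau_{13}\tau_{24}$, $r_3=\tau_{14}\tau_{23}$, and $\Delta$ is the nowhere vanishing modular discriminant. See [Ig2] and [FGS, §5].

**Proposition 4.2.** *Let $g=4$. A pair that is exceptional, or rational with $\beta$ imprimitive, is realizable.*

*Proof.* Here $\dim\mathfrak H_V=3$, so a nonempty zero set of $\Psi$ in $\mathfrak H_V$ has dimension at least 2. By (2) and Baire's theorem:

$(*)$ If $\Psi$ has a zero on $\mathfrak H_V$ and no splitting preserves $V$, then it has an indecomposable zero there.

If $V$ is rational, put $\mathcal D=\mathfrak H_V$. If $V$ is exceptional, a dimension count shows that $W$ is defined over a real quadratic field $K$ and has conjugate $W^\perp$. In this case put $\mathcal D=\mathfrak H(W)\times\mathfrak H(W^\perp)$.

In both cases $\mathcal D\to\mathcal A_4$ factors through an arithmetic quotient of $\mathcal D$. This quotient is a Siegel threefold or a Hilbert–Siegel sixfold. Its Baily–Borel boundary has codimension at least 2, so it contains a complete curve. The Hodge line bundle is ample, so $\Psi$ vanishes somewhere on that curve. Thus $\Psi$ has a zero on $\mathcal D$.

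*The exceptional case.* The group
$$\Gamma_K=\mathrm{Sp}(8,\mathbb Z)\cap\big(\mathrm{Sp}(W)\times\mathrm{Sp}(W^\perp)\big)$$
is an irreducible lattice, so all its orbits in $\mathfrak H(W)$ are dense. The set of $V'\in\mathfrak H(W)$ with $\Psi|_{\mathfrak H_{V'}}\equiv0$ is closed and invariant, hence empty or everything. In either case, using Hurwitz's theorem in the first, zeros of $\Psi$ on $\mathfrak H_{V'}$ persist under small changes of $V'\in\mathfrak H(W)$.

No splitting preserves every point of $\mathfrak H(W)$. Such a splitting would be $\pm1$ on $W$ and, by Galois conjugation, would have the same sign on $W^\perp$. So some $V'\in\mathfrak H(W)$ satisfies the hypotheses of $(*)$. Indecomposability is an open condition, so a neighbourhood of $V'$ in $\mathfrak H(W)$ consists of realizable pairs. The orbit $\Gamma_KV$ meets this neighbourhood.

*The rational case.* By $(*)$, we may assume that a splitting $\iota$ preserves $V$. The lattice $W^\perp\cap H_{\mathbb Z}$ has the same type as $\beta$, so it contains no unimodular sublattice. Hence $\iota|_W\ne\pm1$, and
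$$A=E_1\times E_2,\qquad\beta=a[E_1]+b[E_2],\qquad a,b\ge2 .$$

Take four elliptic curves. Map the first two to $E_1$ by isogenies of degrees $1$ and $a-1$, and the last two to $E_2$ by isogenies of degrees $1$ and $b-1$. Their product has a diagonal period matrix $\tau_0$. The pullback of $H^{1,0}(A)$ to it is a rational pair with invariants $(A,\beta)$. By Lemma 2.1 we may take this pair to be $V$.

Then $\ker P$ is spanned by vectors $u=(u_1,u_2,0,0)^t$ and $v=(0,0,v_3,v_4)^t$ with $c=u_1u_2v_3v_4\ne0$. The space $\mathfrak H_V$ is parametrized by
$$\tau=\tau_0+x\,uu^t+y\,vv^t+s\,(uv^t+vu^t).$$
On it, $r_1=cxy$ and $r_2=r_3=cs^2$. So the lowest-order term of $\Psi|_{\mathfrak H_V}$ at $\tau_0$ is a nonzero multiple of
$$s^6(s^2-4xy).$$

Suppose that all zeros of $\Psi|_{\mathfrak H_V}$ were decomposable. Each set $\mathfrak H_V\cap\operatorname{Fix}\iota$ is a totally geodesic complex submanifold contained in the zero set. So every local branch of the zero set would be smooth. The lowest-order term would then be a product of linear forms, which it is not. Hence there is an indecomposable zero. ∎

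## 5. Curves on abelian surfaces

We now realize the rational pairs. For use in Theorem B, we do so in families along which the periods of a third differential vary freely.

Let $\mathcal T(V)$ be the analytic subset of Teichmüller space on which $V\subset H^{1,0}$. For a pair, it is defined by the $2g$ equations (1). These satisfy one linear relation, because $(P\tau-Q)P^t$ is symmetric. So
$$\dim\mathcal T(V)\ge(3g-3)-(2g-1)=g-2\quad\text{at every point.}\tag{3}$$

Let $V$ be a rational pair. Each point of $\mathcal T(V)$ gives a map $f:C\to A$, up to translation. Call the point *birational* if $f$ is birational onto its image. This is automatic if $\beta$ is primitive. It is an open condition, since it means that some $x\in C$ has $df(x)\ne0$ and $f^{-1}f(x)=\{x\}$.

**Definition.** A *flexible family* is a nonempty complex submanifold $B\subset\mathcal T(V)$ of dimension $g-2$ such that $c\tau:B\to\mathbb C^g$ is an immersion for some constant row vector $c$.

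Let $\varphi_1,\dots,\varphi_g$ be the normalized differentials. By Rauch's variational formula, $d\tau_{ij}(\xi)$ is a fixed nonzero multiple of $\langle\xi,\varphi_i\varphi_j\rangle$. Here the bracket pairs tangent vectors with quadratic differentials. Put $\gamma=\sum c_i\varphi_i$. For any holomorphic family $B\to\mathcal T(V)$, the map $c\tau$ thus has rank $g-2$ at a point exactly when
$$\{\eta\in H^0(K_C):\langle\xi,\gamma\eta\rangle=0\text{ for all }\xi\in TB\}=V.\tag{4}$$
This condition is Zariski open in $\gamma$. By Lemma 2.1, the existence of a flexible family depends only on $(A,\beta,g)$.

**Proposition 5.1.** *If a rational pair $V$ satisfies neither* (H1) *nor* (H2), *then $\mathcal T(V)$ contains a flexible family.*

We need four lemmas.

**Lemma 5.2.** *If $g\le4$, every nonempty open subset of $\mathcal T(V)$ contains a flexible family.*

*Proof.* By Torelli's theorem, $\tau$ has discrete fibres. By (3), the open set contains a submanifold of dimension $g-2$ on which $\tau$ is an immersion. This suffices if $g\le3$.

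If $g=4$, the image of $d\tau$ is spanned by two independent elements $q_1,q_2\in\operatorname{Sym}^2(\ker P)$. The Jacobian of two non-proportional binary quadratic forms is nonzero. So $cq_1$ and $cq_2$ are independent for general $c$. ∎

The next lemma is a standard argument from the theory of equigeneric families.

**Lemma 5.3.** *The birational locus of $\mathcal T(V)$ has pure dimension $g-2$, and $f$ is an immersion on a dense open subset of it.*

*Proof.* Let $B$ be a small smooth open piece of this locus. Including translations, we get a family of curves $\mathcal C\to B\times A$ and a map $\mathbf f:\mathcal C\to A$.

Given a tangent vector $\xi$ to $B\times A$, contract $\mathbf f^*(dz_1\wedge dz_2)$ with local lifts of $\xi$, and restrict to the fibre $C$. The result is a well-defined holomorphic 1-form $\eta_\xi$. It vanishes on the zero divisor $Z_f$ of $df$.

The map $\xi\mapsto\eta_\xi$ is injective at a general point. Otherwise there is a nonvanishing local vector field in its kernel. Over an integral curve of this field, $\mathbf f$ has rank one, so the image $f(C)$ is constant. Then its normalization $C$ is constant. The translation is constant too, since an ample divisor has finite stabilizer. This is a contradiction.

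At a general point, (3) now gives
$$g\le\dim B+2\le h^0(K_C-Z_f)\le g.$$
As $K_C$ has no base points, $Z_f=0$. ∎

After shrinking, we may therefore assume that a birational flexible family is open in $\mathcal T(V)$ and consists of immersions.

**Lemma 5.4 (adding a handle).** *If $(A,\beta)$ has a birational flexible family in genus $h$, and $2h-2<\beta^2$, then it has one in genus $g=h+1$.*

*Proof.* Let $B$ be the given family, shrunk as above, and let $c_0$ be its row vector. Take a member $f:D\to A$. Its image has arithmetic genus $\beta^2/2+1>h$, so it is singular. Since $f$ is an immersion, there are points $x\ne y$ with $f(x)=f(y)$.

Identify $x$ and $y$. This gives a stable curve $C_0$ of genus $g$ with a map to $A$. Let $\mathcal K$ be its Kuranishi space, of dimension $3g-3$, and let $t$ be the smoothing parameter of the node. The divisor $t=0$ parametrizes pointed curves $(D',x',y')$ near $(D,x,y)$.

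Extend the symplectic basis of $D$ by the vanishing cycle $a_g$ and a cycle $b_g$ running from $x$ to $y$. By [Fa, Ch. III], the period matrix has the form
$$\tau=\begin{pmatrix}\tau'&z^t\\ z&\frac1{2\pi i}\log t+w\end{pmatrix},$$
with $\tau',z,w$ holomorphic on $\mathcal K$. On $t=0$, the matrix $\tau'$ is the period matrix of $D'$, and $z=\int_{x'}^{y'}(\varphi_1,\dots,\varphi_h)$.

The homomorphism $H_1(S,\mathbb Z)\to H_1(C_0,\mathbb Z)\to H_1(A,\mathbb Z)$ defines a rational pair in genus $g$ with invariants $(A,\beta)$. It kills $a_g$, so $P=(P'\ 0)$ and $Q=(Q'\ q)$. The equations (1) become
$$P'\tau'=Q',\qquad P'z^t=q .$$
They are holomorphic on $\mathcal K$ and hold at $C_0$. As in (3), their zero set $Z$ has dimension at least $g-2$ everywhere.

The two forms $P\varphi$ have zero $a_g$-period, so their primitives extend holomorphically over the node. Thus $Z$ carries a family of maps to $A$ extending the map on $C_0$. After shrinking $\mathcal K$, all these maps are birational onto their images.

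The set $Z_0=Z\cap\{t=0\}$ has dimension at least $g-3$ everywhere. Forgetting $x',y'$ maps $Z_0$ to $B$. The fibres are finite, since a birational map identifies only finitely many pairs of points. As $\dim B=g-3$, the set $Z_0$ has pure dimension $g-3$. So $Z_0$ is nowhere dense in $Z$, and $Z_0\to B$ is a local isomorphism at some point $s_0$.

For a large number $\lambda$, the map $\lambda c_0\tau'+z$ is an immersion on $Z_0$ at $s_0$. Put $c=(\lambda c_0,1)$. Exponentiating the last coordinate of $c\tau$ gives the holomorphic map
$$\Phi=\big(\lambda c_0\tau'+z,\ \ t\,e^{2\pi i(\lambda c_0z^t+w)}\big):Z\to\mathbb C^g .$$
Its fibre through $s_0$ lies in $Z_0$, so $s_0$ is isolated in that fibre. Hence $\Phi$ has discrete fibres near $s_0$. It is therefore an immersion at a general nearby point of $Z$. At such a point $t\ne0$, so $c\tau$ is an immersion there too. ∎

**Lemma 5.5 (covers).** *Suppose that $(A,\beta')$ has a flexible family in genus $h$. If $m\ge2$ and $g\ge(2m-1)(h-1)+m$, then $(A,m\beta')$ has a flexible family in genus $g$.*

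*Proof.* Let $D$ be a member of the given family $B$. By hypothesis, $g-1-m(h-1)\ge(m-1)h$. Choose disjoint general finite sets $T_1,\dots,T_{m-1}\subset D$, each with at least $h$ points, and with $g-1-m(h-1)$ points in total.

Take copies $D_0,\dots,D_{m-1}$ of $D$, and glue $D_i$ to $D_0$ along $T_i$. This gives a nodal curve $C_0$ of arithmetic genus $g$, with a map $\rho_0:C_0\to D$ of degree $m$. A section of $\rho_0^*K_D$ is a tuple of 1-forms $(\eta_i)$ such that $\eta_i-\eta_0$ vanishes on $T_i$. This forces $\eta_i=\eta_0$. So $h^0(\rho_0^*K_D)=h$.

At each node, replace the local model $w^2=z^2$ by $w^2=z^2-\varepsilon$, where $z$ is a coordinate on $D$. For small $\varepsilon\ne0$ we get a simply branched cover $\rho:C\to D$, with $C$ smooth of genus $g$. It is surjective on $H_1$, because $D_0$ minus some discs embeds in $C$. By semicontinuity,
$$H^0(C,\rho^*K_D)=\rho^*H^0(D,K_D).\tag{5}$$

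Let $B'$ be the family obtained by moving $D$ in $B$ and moving the branch points freely. The trace $\rho_*$ on 1-forms is surjective. So we can choose $\gamma\in H^0(K_C)$ that vanishes at no ramification point and such that $\rho_*\gamma$ satisfies (4) for $B$. We verify (4) for $B'$ and $\gamma$.

Suppose that $\langle\xi,\gamma\eta\rangle=0$ for all $\xi\in TB'$. The vector that moves a single branch point evaluates quadratic differentials at the corresponding ramification point, up to a nonzero factor. So $\eta$ vanishes on the ramification divisor. By (5), $\eta=\rho^*\eta_0$ for a 1-form $\eta_0$ on $D$.

Pullback commutes with the Gauss–Manin connection. For $\xi$ lying over $\bar\xi\in TB$, the projection formula therefore gives
$$0=\langle\xi,\gamma\,\rho^*\eta_0\rangle=\langle\bar\xi,(\rho_*\gamma)\,\eta_0\rangle .$$
By (4) for $B$, the form $\eta_0$ is pulled back from $A$. So $c\tau$ has rank $g-2$ on $B'$, and a suitable slice of $B'$ is a flexible family. ∎

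*Proof of Proposition 5.1.*

**Case I: $2g-2\le\beta^2$.** If $g=2$, use Proposition 4.1. Assume $g\ge3$.

If $\beta$ is primitive, then $(A,\beta)$ occurs in genus 3, and it is realizable there by Proposition 4.1. Lemmas 5.2 and 5.4 then give flexible families in all genera from 3 to $\beta^2/2+1$.

If $\beta$ is imprimitive, Lemma 2.1 shows that $g\ge4$ and that $(A,\beta)$ occurs in genus 4. It is realizable there by Proposition 4.2. If some genus 4 realization is birational, we conclude by Lemmas 5.2 and 5.4.

Otherwise, each genus 4 realization is a cover, of degree $m\ge2$, of the normalization $D$ of its image. Since $H_1(D,\mathbb Z)$ surjects onto $H_1(A,\mathbb Z)$, the Riemann–Hurwitz formula shows that $D$ has genus 2 and that $m\le3$. Hence $A=\operatorname{Jac}D$ and $\beta=m\Theta$.

If $m=3$, all these covers are unramified. There are then only countably many of them, contradicting (3). So $\beta=2\Theta$ and $g\in\{4,5\}$. Lemma 5.2 handles $g=4$. Lemma 5.5, with $h=m=2$, handles $g=5$.

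**Case II: $2g-2>\beta^2$.** Since (H2) fails, we can write $\beta=m\beta'$ with $m$ prime and $\beta'\cdot E\ne1$ for every elliptic curve $E$. Put $h=\beta'^2/2+1$. By Lemma 2.1, $(A,\beta')$ occurs in genus $h$. By Case I, it has a flexible family there. Finally,
$$g\ge m^2(h-1)+2\ge(2m-1)(h-1)+m,$$
so Lemma 5.5 applies. ∎

## 6. Proofs of Theorems A and B

We use the notation of §3 for $Y=\mathcal M_g[3]$. The fibre $p^{-1}(V)$ is then locally isomorphic to $\mathcal T(V)$. We have $e=g-2$ for pairs and $e=0$ for triples.

*Proof of Theorem A.* Suppose that $V$ is realizable. Haupt's obstruction excludes (H1). Suppose further that $V$ is rational with $\beta^2<2g-2$, and let $f:C\to A$ realize it. By adjunction, $f$ is not birational onto its image $D$. So $\beta=m[D]$ with $m\ge2$, and $\beta$ is imprimitive.

If $\beta=p\beta_0$ with $p$ prime and $\beta_0\cdot E=1$, then $\beta_0$ is primitive, so $[D]=\beta_0$. Then $D\to A/E$ is birational. This contradicts the surjectivity of $f$ on $H_1$. So (H2) fails.

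Conversely, assume that neither (H1) nor (H2) holds. Proposition 4.1 covers $g\le3$, Proposition 4.2 covers the remaining exceptional pairs, and Proposition 5.1 covers the rational pairs. So we may assume that $V$ is non-exceptional, and that $V_{\rm rat}$ is zero or a line of degree at least 2.

By Haupt's theorem, there are a marked curve $C$ and a nonzero form $\alpha\in H^0(K_C)$ with $V_{\rm rat}\subset\mathbb C\alpha$. Choose $\alpha'\in H^0(K_C)$ with no zero in common with $\alpha$. Then $\alpha H^0(K_C)+\alpha'H^0(K_C)$ has dimension $2g-1$.

By Rauch's formula, the annihilator of this space is the Zariski tangent space to the equations (1) for $\langle\alpha,\alpha'\rangle$. So $\mathcal T(\langle\alpha,\alpha'\rangle)$ has dimension $g-2$ at $C$, and $\langle\alpha,\alpha'\rangle\in\mathcal O$. Thus the open set $\mathcal O$ meets the manifold of pairs containing $V_{\rm rat}$. By Corollary 3.4, $V$ is realizable. ∎

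*Proof of Theorem B(1).* Subspaces of realizable spaces are realizable, so necessity follows from Theorem A and Haupt's theorem. For sufficiency we verify the hypothesis of Corollary 3.4.

Suppose first that $V_{\rm rat}$ is a pair. By Proposition 5.1, there is a flexible family $B\subset\mathcal T(V_{\rm rat})$. Consider the map
$$\mathbb C^g\times B\to H_{\mathbb C},\qquad(c,s)\mapsto(c,\,c\tau(s)).$$
Its value at $(c,s)$ is the class of a holomorphic form on the curve $s$. It takes values in $V_{\rm rat}^\perp$, which has dimension $2g-2$. By flexibility, it has rank $2g-2$ somewhere. So its image contains an open subset of $V_{\rm rat}^\perp$. Hence the realizable triples have nonempty interior among the triples containing $V_{\rm rat}$.

Now suppose that $\dim V_{\rm rat}\le1$. Choose a rational line $\ell\supset V_{\rm rat}$ of degree $d\ge2$, and let $E$ be its elliptic curve. Take any elliptic curve $E'$ and an integer $d'\ge g$ prime to $d$. Put
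$$A=E\times E',\qquad\beta=d[E]+d'[E'].$$
This class is primitive, has $\beta^2\ge2g-2$, and has degree at least 2 on every elliptic curve. By Lemma 2.1, there is a rational pair $V_2\supset\ell$ with these invariants.

Proposition 5.1 gives a flexible family $B$ for $V_2$, with a row vector $c$. The family is birational, so by Lemma 5.3 we may take it open in $\mathcal T(V_2)$. For $s\in B$, let $\gamma=(c,c\tau(s))$. Since $c\tau$ is an immersion, $\gamma\notin V_2$, and $s$ is an isolated point of $\mathcal T(V_2+\mathbb C\gamma)$. As $e=0$, the triple $V_2+\mathbb C\gamma$ lies in the open set $\mathcal O$. It contains $V_{\rm rat}$, as required. ∎

*Proof of Theorem B(2).* We have just seen that $\mathcal O\subset X_3$ is nonempty. It is invariant under $\Gamma=\mathrm{Sp}(2g,\mathbb Z)$.

Fix a triple $V_*$, put $W_*=W(V_*)$, and let $U'=\mathrm{Sp}(W_*)\times\mathrm{Sp}(W_*^\perp)$. Each rational subspace $W=hW_*$ gives a closed orbit $\Gamma hU'\subset\Gamma\backslash G$ of finite volume. Different types give different orbits.

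The group $U'$ is semisimple without compact factors and has finite centralizer. It is a maximal connected subgroup, because its adjoint action on the complement $W_*\otimes W_*^\perp$ is irreducible. For such a group, every infinite sequence of distinct closed orbits equidistributes in $\Gamma\backslash G$ ([MS]; see also [EMV]).

So all but finitely many of these orbits meet the nonempty open set $\{\Gamma h:hV_*\in\mathcal O\}$. For the corresponding types, $\mathcal O\cap\mathfrak H(W)\ne\emptyset$. Lemma 3.2 completes the proof. ∎

## References

[As] V. Aslanyan, *Modular Existential Closedness*, arXiv:2610.35409.

[BJJP] M. Bainbridge, C. Johnson, C. Judge, I. Park, *Haupt's theorem for strata of abelian differentials*, arXiv:2002.12901.

[Br] H.-J. Brasch, *Lifting level D-structures of abelian varieties*, Arch. Math. 60 (1993).

[BSY] F. Bogomolov, F. Soloviev, M. Yotov, preprint, as cited in [De] and [Ka].

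[CDF] G. Calsamiglia, B. Deroin, S. Francaviglia, *A transfer principle: from periods to isoperiodic foliations*, Geom. Funct. Anal. 33 (2023).

[De] R. Déev, *Haupt–Kapovich theorem revisited*, arXiv:2010.15359.

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[ES] S. Eterović, T. Scanlon, *Likely intersections*, arXiv:2211.10592.

[Fa] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352, Springer, 1973.

[FGS] H. Farkas, S. Grushevsky, R. Salvati Manni, *An explicit solution to the weak Schottky problem*, arXiv:1710.02938.

[Ha] O. Haupt, *Ein Satz über die Abelschen Integrale 1. Gattung*, Math. Z. 6 (1920).

[Ig1] J. Igusa, *On the irreducibility of Schottky's divisor*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[Ig2] J. Igusa, *Problems on abelian functions at the time of Poincaré and some at present*, Bull. Amer. Math. Soc. 6 (1982).

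[Ka] M. Kapovich, *Periods of abelian differentials and dynamics*, arXiv:1710.11234.

[KLM] A. L. Knutsen, M. Lelli-Chiesa, G. Mongardi, *Severi varieties and Brill–Noether theory of curves on abelian surfaces*, arXiv:1503.04465.

[LF] T. Le Fils, *Periods of abelian differentials with prescribed singularities*, arXiv:2003.02216.

[MPT] N. Mok, J. Pila, J. Tsimerman, *Ax–Schanuel for Shimura varieties*, Ann. of Math. 189 (2019).

[MS] S. Mozes, N. Shah, *On the space of ergodic invariant measures of unipotent flows*, Ergodic Theory Dynam. Systems 15 (1995).

[OU] F. Oort, K. Ueno, *Principally polarized abelian varieties of dimension two or three are Jacobian varieties*, J. Fac. Sci. Univ. Tokyo 20 (1973).

[PT] J. Pila, J. Tsimerman, *Ax–Lindemann for $\mathcal A_g$*, Ann. of Math. 179 (2014).

[Ra] M. Ratner, *Raghunathan's topological conjecture and distributions of unipotent flows*, Duke Math. J. 63 (1991).

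[Sh] N. Shah, *Uniformly distributed orbits of certain flows on homogeneous spaces*, Math. Ann. 289 (1991).

[Za] A. Zahariuc, *The Severi problem for abelian surfaces in the primitive case*, arXiv:1811.01281.
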